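\documentclass[12pt,reqno]{amsart}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{rem}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\dimh}{\dim_{\rm H}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cV}{\mathcal V}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}

\begin{document}
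\title[Shrinking targets for non-conformal expanding maps]{Dimension theory of shrinking targets for non-conformal expanding maps of tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $T$ be a $C^{1+\alpha}$ expanding map of the $d$-torus and let $(E_n)$ be any sequence of open sets. We prove that the Hausdorff dimension of
\[\{x\colon T^nx\in E_n\text{ for infinitely many }n\}\]
is the critical exponent of the series $\sum_n e^{nP(s)}\cH^s_\infty(E_n)$, where $P$ is the singular value pressure and $\cH^s_\infty$ is Hausdorff content. For balls this is the Hill--Velani equation $P(s)=s\tau$. The only hypothesis is an explicit twisting condition at periodic points. No conformality, domination or bunching is assumed. The condition is generic in every dimension, and on $\T^2$ it can fail only if an iterate of $T$ preserves a continuous field of one or two lines. It follows that the lattice corrections in the dimension theory of matrix transformations disappear under arbitrarily small perturbations.

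The proof rests on a mass transference principle for preimages of arbitrary sets, obtained from a differential inequality for a Gaussian $L^{1+\eps}$ energy.
\end{abstract}

\maketitle

\section{Introduction}

Let $d\ge1$ and $\T^d=\R^d/\Z^d$. Throughout, $T\colon\T^d\to\T^d$ is a $C^{1+\alpha}$ map, $0<\alpha\le1$, which is \emph{expanding}: there are $C>0$ and $\vartheta\in(0,1)$ with $\|(D_xT^n)^{-1}\|\le C\vartheta^n$ for all $x$ and $n$. For a sequence $\mathcal E=(E_n)_{n\ge1}$ of open subsets of $\T^d$, put
\[W(T,\mathcal E)=\{x\in\T^d\colon T^nx\in E_n\text{ for infinitely many }n\}.\]
When $E_n=B(y,\psi(n))$, this is the shrinking target set $S(\psi,y)$ of Hill and Velani \cite{HV95}.

For conformal maps, the dimension of $S(\psi,y)$ solves a pressure equation. For non-conformal maps, the components of $T^{-n}E_n$ are long and thin, and they may cluster so that one small ball covers many of them. Hu, Huang, Li and Wu \cite{HHLW} studied this effect for linear maps. There the components are translates of one ellipsoid by a lattice, and clustering can be estimated through successive minima. A nonlinear map has no such lattice.

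\subsection{Set-up of the problem and main results}\leavevmode

\medskip
\noindent\textbf{Problem 1:} \emph{What is $\dimh W(T,\mathcal E)$ when $T$ is neither conformal nor linear?}
\medskip

For an ergodic measure $\mu$ with entropy $h(\mu)$ and Lyapunov exponents $\chi_1\le\dots\le\chi_d$, and for $k-1\le s\le k\le d$, put
\[\chi^s(\mu)=\chi_1+\dots+\chi_{k-1}+(s-k+1)\chi_k,\qquad P(s)=\sup_{\mu\text{ ergodic}}\big(h(\mu)-\chi^s(\mu)\big).\]
The \emph{singular value pressure} $P$ is continuous and strictly decreasing on $[0,d]$, and $P(d)=0$. Let $\cH^s_\infty(E)$ be the infimum of $\sum r_i^s$ over all covers of $E$ by balls of radii $r_i$.

Given invertible matrices $A_1,A_2,\dots$, call a subspace $F$ \emph{fast} if $|A_mv|/|A_mv'|\to0$ whenever $v\in F$ and $v'\notin F$. There is at most one fast subspace of each dimension.

Lift $T$ to a diffeomorphism of $\R^d$, still denoted by $T$. A \emph{branch of order $n\ge1$} is a map $f(x)=T^{-n}(x+z)$ with $z\in\Z^d$. Compositions of branches are branches. Each branch $f$ has a globally attracting fixed point $x_f$, which is a lift of a periodic point. Let $|\lambda_1|\ge\dots\ge|\lambda_d|$ be the moduli of the eigenvalues of $D_{x_f}f$, and call $k$ a \emph{gap} of $f$ if $|\lambda_k|>|\lambda_{k+1}|$.

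For a gap $k$, let $\Sigma_k$ be the invariant $k$-plane belonging to $\lambda_1,\dots,\lambda_k$. For every $x\in\R^d$, the sequence $(D_xf^m)_m$ has a fast $(d-k)$-plane $F_k(x)$; see Section \ref{s:dyn}. It is the strong unstable space at $x$ along a backward orbit tending to the periodic orbit.

\begin{definition}[\textbf{twisting}]
A vector $z\in\Z^d$ is \emph{admissible} for a branch $f$ if $F_k(x_f+z)\cap\Sigma_k=\{0\}$ for all gaps $k$ of $f$. The map $T$ is \emph{twisting} if, for every branch $f$, every gap $k$ of $f$ and every $k$-plane $V$, there is an admissible $z$ with $F_k(x_f+z)\cap V=\{0\}$.
\end{definition}

The name and the idea of this condition come from Bonatti and Viana \cite{BoV}. Let $\mathcal G^s(\T^d)$ be Falconer's class of sets with large intersections \cite{F}.

\begin{thm}\label{main}
Let $T$ be twisting and let $\mathcal E=(E_n)$ be any sequence of open sets. Then
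\[\dimh W(T,\mathcal E)=s_*:=\inf\Big\{s\in(0,d]\colon\sum_{n\ge1}e^{nP(s)}\cH^s_\infty(E_n)<\infty\Big\},\]
where $\inf\emptyset=d$. If $s_*>0$, then $W(T,\mathcal E)\in\mathcal G^{s_*}(\T^d)$.
\end{thm}

Thus the position, orientation and shape of a target matter only through its Hausdorff content, as in the conformal case.

\medskip
\noindent\textbf{Problem 2:} \emph{Which expanding maps are twisting?}
\medskip

\begin{thm}\label{which}
\begin{enumerate}
\item For every $d$ and $r\in\{2,3,\dots,\infty\}$, the twisting maps are residual among the $C^r$ expanding maps of $\T^d$.
\item Let $d=2$. If $T$ is not twisting, then an iterate of $T$ preserves a continuous field of lines or of pairs of lines. At some periodic point whose eigenvalues have different moduli, this field contains the more strongly expanded eigenline.
\end{enumerate}
\end{thm}

\subsection{Applications to shrinking target sets}

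Let $\psi\colon\mathbb N\to(0,1]$ be arbitrary and put $\tau=\liminf_n-\frac1n\log\psi(n)$.

\begin{cor}\label{balls}
Let $T$ be twisting. For every $y\in\T^d$, the dimension of $S(\psi,y)$ is the unique root of
\[P(s)=s\tau\]
if $\tau<\infty$, and it is $0$ if $\tau=\infty$.
\end{cor}

Let $A$ be an expanding integer matrix whose eigenvalues have moduli $e^{l_1}\le\dots\le e^{l_d}$. For $T=A$, the root of $P(s)=s\tau$ is
\[\hat s=\min_{1\le i\le d}\frac{il_i+\sum_{j>i}l_j}{\tau+l_i}.\]
The true dimension can be smaller \cite{LLVZ,HHLW}. This deficit is unstable.

\begin{cor}\label{limit}
Let $\tau<\infty$. If twisting maps $T_j$ converge to $A$ in the $C^1$ topology, then the dimensions of their shrinking target sets converge to $\hat s$.
\end{cor}

\begin{example}\label{ex}
Let $T_a(x_1,x_2)=(2x_1+a\sin2\pi x_2,\,16x_2)$ and $\psi(n)=2^{-n}$. For every $y\in\T^2$,
\[\dimh S(\psi,y)=\begin{cases}3/2&\text{if }a=0,\\ 8/5&\text{if }a\ne0.\end{cases}\]
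In particular, twisting cannot be omitted from Theorem \ref{main}.
\end{example}

\begin{rem}
A linear map is twisting only if $l_1=l_d$. Theorem \ref{main} therefore complements the linear theory, and it does not decide the conjecture made in \cite{HHLW}. Recurrence sets are not treated here.
\end{rem}

\subsection{Connection to previous works}

\subsubsection{Dynamical Diophantine approximation}
Hill and Velani \cite{HV95,HV97} obtained the equation $P(s)=s\tau$ for expanding rational maps. For integer matrices they obtained $\hat s$ when $\tau>l_d-l_1$ \cite{HV99}, a range in which clustering plays no role. Smaller $\tau$ are studied in \cite{LLVZ,HPWZ,HHLW}. Other non-conformal results concern carpets \cite{BR} and self-affine sets with almost every translation vector \cite{KR,BT}; see the survey \cite{HHL}. These systems are all affine. We know of no earlier formula for a general class of nonlinear non-conformal maps.

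\subsubsection{Non-conformal repellers and projections}
The singular value pressure bounds the dimension of a repeller from above \cite{Z}, and our upper bound uses the same covering argument. For equality, see \cite{BHR,FS} and the recent papers \cite{LPTX,LPZ} on surface repellers and self-affine sets. Those results concern invariant sets and measures. Here the measure to be pulled back lives on an arbitrary target and has no invariance.

Proposition \ref{linear} below is a projection theorem of Marstrand type for random fast planes. Sharp theorems of this kind, for directions that are non-concentrated at all scales, were recently proved by Orponen and Shmerkin \cite{OS} and by Cohen, Shmerkin, Wang and Zakharov \cite{CSWZ}. B\'enard and He \cite{BH} used projection estimates to gain dimension along random walks. Our proof does not use these results. It gives an energy inequality with the optimal exponent, in a form that can be iterated along nonlinear orbits.

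Three ideas in the proof are borrowed. Differentiating an $L^q$ norm along a Gaussian flow is in the spirit of Bennett, Carbery and Tao \cite{BCT}. Deducing translation invariance from two product structures follows the high entropy method of Einsiedler and Katok \cite{EK}. The first step of Lemma \ref{system} is the horseshoe construction of Katok and of Cao, Pesin and Zhao \cite{CPZ}.

\subsubsection{Mass Transference Principle}
The principles for balls \cite{BV}, rectangles \cite{WW,HHLW} and open sets \cite{KoR} must allow for the worst arrangement of the sets. For this reason their bounds need not be sharp for a given system \cite{HHLW}. The principle in Section \ref{s:mtp} says that twisting forces the best arrangement.

\subsection{Organization of the paper}
Section \ref{s:mtp} states the transference principle, Section \ref{s:pre} collects standard tools, and Section \ref{s:proof} proves the principle. Theorem \ref{main} is proved in Section \ref{s:main}, and the remaining results in Section \ref{s:rest}.

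\section{Mass Transference Principle for expanding maps}\label{s:mtp}

We write $g\eta$ for the image of a measure $\eta$ under a map $g$. For $s,\eps>0$ and a finite measure $\eta$ on $\T^d$ or $\R^d$, the Wolff energy \cite{HW} is
\[\cI(\eta)=\int_0^\infty\!\!\int\Big(\frac{\eta(B(x,r))}{r^s}\Big)^{\eps}d\eta(x)\,\frac{dr}r.\]
A bi-Lipschitz map changes it by a bounded factor.

\begin{thm}\label{mtp1}
Let $T$ be twisting, $s\in(0,d)\setminus\Z$ and $0<p<P(s)$. There are $\eps\in(0,1]$, $C$ and $n_0$ with the following property. For every probability measure $\eta$ on $\T^d$ and every $n\ge n_0$, there is a probability measure $\eta_n$ such that
\[T^n\eta_n=\eta\qquad\text{and}\qquad\cI(\eta_n)\le C\big(1+e^{-\eps np}\,\cI(\eta)\big).\]
\end{thm}

\begin{thm}\label{mtp2}
Let $T$ be twisting, $0<s<t\le d$ and $p<P(s)<p'$. There are $C$ and $n_0$ such that, for all Borel sets $E\subset\T^d$ and all $n\ge n_0$,
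\[C^{-1}\min\{1,\,e^{np}\cH^t_\infty(E)\}\le\cH^s_\infty(T^{-n}E)\le Ce^{np'}\cH^s_\infty(E).\]
\end{thm}

\section{Preliminaries}\label{s:pre}

We write $a\lesssim b$ for $a\le Cb$, and $a\asymp b$ for $a\lesssim b\lesssim a$. Lebesgue measure is $\mathcal L^d$.

\subsection{Sets with large intersection}
By Frostman's lemma \cite[Theorem 8.8]{M}, a Borel set $E$ with $\cH^t_\infty(E)>0$ carries a probability measure with $\eta(B(x,r))\lesssim r^t/\cH^t_\infty(E)$ for all $x$ and $r$. Sets in $\mathcal G^s$ have dimension at least $s$, and $\mathcal G^s=\bigcap_{t<s}\mathcal G^t$. The next criterion goes back to Persson and Reeve \cite{PR}.

\begin{lem}[{\cite[Lemma 3.1]{HHLW}}]\label{lip}
Let $\mu_n$ be probability measures carried by open sets $O_n\subset\T^d$. Suppose that there is $C$ such that every ball $B$, of radius $r$, satisfies
\[\sup_n\mu_n(B)\le Cr^s,\qquad C^{-1}\mathcal L^d(B)\le\liminf_n\mu_n(B)\le\limsup_n\mu_n(B)\le C\mathcal L^d(B).\]
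Then $\limsup_nO_n\in\mathcal G^s(\T^d)$.
\end{lem}

\subsection{Expanding maps}\label{s:dyn}
We use four standard facts. In (F3) and (F4), $\mu$ is ergodic and $\delta>0$.

\smallskip
(F1) Let $k$ be a gap of a branch $f$. The fast plane $F_k(x)$ exists and is continuous in $x$ and in $T$ (for the $C^1$ topology). Moreover $D_xf^m(V)\to\Sigma_k$, uniformly on compact sets of pairs $(x,V)$ in which $V$ is a $k$-plane complementary to $F_k(x)$. Near $x_f$ this is the invariant cone argument, and the general case follows by applying an iterate of $f$.

\smallskip
(F2) For a matrix $B$ with singular values $\alpha_1\ge\dots\ge\alpha_d$, put $\phi^s(B)=\alpha_1\cdots\alpha_{k-1}\alpha_k^{s-k+1}$, where $k=\lceil s\rceil$. The sets $T^{-n}(y)$ are $(n,r)$-separated for a fixed $r$. So the subadditive variational principle \cite{CFH} gives
\[\limsup_{n\to\infty}\frac1n\log\sup_{y\in\T^d}\sum_{T^nx=y}\phi^s\big((D_xT^n)^{-1}\big)\le P(s).\]

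(F3) (Brin--Katok \cite{BK}.) Let $B_n(x,r)$ be the Bowen ball. For small $r$, the set of $x$ with $\mu(B_n(x,r))>e^{-n(h(\mu)-\delta)}$ has $\mu$-measure tending to $0$ as $n\to\infty$.

\smallskip
(F4) (Oseledets--Pesin reduction \cite[Chapter 3]{BP}.) Let $(\hat T,\hat\mu)$ be the natural extension, with points $\hat x=(x_j)_{j\in\Z}$. Let $\mathscr D$ be the compact set of block diagonal matrices with one block for each distinct exponent, taken in increasing order, such that the block of $\chi_i$ has size equal to its multiplicity and singular values in $[e^{-\chi_i-\delta},e^{-\chi_i+\delta}]$. There is a measurable $GL_d(\R)$-valued function $\Psi$ such that, almost everywhere,
\[\Psi(\hat x)^{-1}(D_{x_0}T)^{-1}\Psi(\hat T\hat x)\in\mathscr D,\qquad\lim_{j\to\pm\infty}\tfrac1j\log\|\Psi(\hat T^j\hat x)^{\pm1}\|=0.\]

\section{The proofs of Theorem \ref{mtp1} and Theorem \ref{mtp2}}\label{s:proof}

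We first replace $\cI$ by a comparable smooth functional $\cY$. Under a block diagonal flow, $\cY$ changes at the optimal rate, up to a good term of order $1$ and a bad term of order $\eps$. We then construct a large family of branches with twisted fast planes. On average over this family, the good term absorbs the bad one when $\eps$ is small.

Fix $s\in(0,d)\setminus\Z$, and let $q=1+\eps$ with $0<\eps\le1$. In Sections \ref{s:lem}--\ref{s:lin}, $\eta$ is a nonzero finite measure on $\R^d$ with compact support and $\cI(\eta)<\infty$. \emph{Constants in these sections depend on neither $\eps$ nor $\eta$.}

\subsection{Some lemmata on Gaussian energy}\label{s:lem}
Let $\varphi$ be the standard Gaussian density, let $\varphi_0(x)=(1+|x|)^{-d-1}$, and put
\[u=\eta*\varphi,\qquad\ell=\log u,\qquad w=\eta*\varphi_0.\]
Subscripts on $u$ and $\ell$ denote partial derivatives. Under the probability measure $\varphi(x-v)\,d\eta(v)/u(x)$, the vector $v-x$ has mean $\nabla\ell(x)$ and covariance $\mathrm{Id}+\nabla^2\ell(x)$. Its higher cumulants are the higher derivatives of $\ell$. Hence $1+\ell_{jj}\ge0$. By Jensen's inequality, each polynomial $\Pi$ in the derivatives of $\ell$ satisfies, for some $b$,
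\begin{equation}\label{moment}
u(x)|\Pi(x)|\lesssim\int(1+|x-v|)^b\varphi(x-v)\,d\eta(v)\lesssim w(x).
\end{equation}
Since $\varphi_0\lesssim\varphi*\varphi_0$, Young's inequality gives
\begin{equation}\label{young}
\int u^q|\Pi|\lesssim\int w^q\lesssim\int u^q.
\end{equation}
Define
\[\langle\Pi\rangle_\eta=\int u^q\,\Pi\,dx,\qquad[\Pi](\eta)=\int_0^\infty\langle\Pi\rangle_{(r\,\mathrm{Id})\eta}\;r^{\eps s}\,\frac{dr}r.\]
We use the non-negative functionals
\[\cV=[1],\qquad\cA_j=[1+\ell_{jj}],\qquad\cM_k=\sum_{i\le k<j}[\ell_{ij}^2],\qquad\cQ_k=\sum_{i\le k<j}[\ell_i^2(1+\ell_{jj})].\]
Both $\langle1\rangle_\eta$ and $\int\eta(B(x,1))^\eps d\eta(x)$ are comparable to $\sum\eta(Q)^q$, summed over the unit grid cubes $Q$. Therefore
\begin{equation}\label{compare}
\cV\asymp\cI,\qquad|[\Pi]|\lesssim\cV.
\end{equation}

Let $\partial_j$ denote the derivative of a functional at $t=0$ when the $j$-th coordinate of $\eta$ is stretched by $e^t$. These derivatives commute. A dilation by $c$ multiplies $[\Pi]$ by $c^{-\eps s}$, so
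\begin{equation}\label{euler}
(\partial_1+\dots+\partial_d)[\Pi]=-\eps s\,[\Pi].
\end{equation}

\begin{lem}\label{deriv}
We have $\partial_j\cV=-\eps\cA_j$, $\ 0\le\cA_j\le\cV$ and $\sum_j\cA_j=s\cV$. For $i\ne j$,
\[\partial_i\cA_j=\partial_j\cA_i=-\eps\cA_j-\cD_{ij},\qquad\text{where}\quad\cD_{ij}=q\big[2\ell_{ij}^2+2\eps\ell_i\ell_j\ell_{ij}-\eps\ell_i^2(1+\ell_{jj})\big].\]
\end{lem}

\begin{proof}
Integration by parts gives
\begin{equation}\label{ibp}
\langle\partial\Pi/\partial x_j+q\ell_j\Pi\rangle=0.
\end{equation}
In particular $\langle\ell_{jj}\rangle=-q\langle\ell_j^2\rangle$, so $\cA_j=\cV-q[\ell_j^2]\le\cV$.

Stretch $\eta$ by $e^t$ in the $j$-th coordinate, and undo the stretch by a change of variables in the integral. This multiplies the integral by $e^{-\eps t}$ and replaces $\varphi$ by the Gaussian of variance $e^{-2t}$ in $x_j$. At $t=0$ the heat equation gives $\dot u=-u_{jj}$, that is, $\dot\ell=-\ell_{jj}-\ell_j^2$. Hence
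\[\partial_j\langle1\rangle=-\eps\langle1\rangle-q\langle\ell_{jj}+\ell_j^2\rangle=-\eps\langle1+\ell_{jj}\rangle\]
and, for $i\neq j$,
\[\partial_j\langle\ell_i^2\rangle=-\big\langle\eps\ell_i^2+q\ell_i^2(\ell_{jj}+\ell_j^2)+2\ell_i\ell_{ijj}+4\ell_i\ell_j\ell_{ij}\big\rangle.\]
Adding \eqref{ibp} with $\Pi=\ell_i^2\ell_j+2\ell_i\ell_{ij}$ gives
\[\partial_j\langle\ell_i^2\rangle=\big\langle2\ell_{ij}^2+2\eps\ell_i\ell_j\ell_{ij}-\eps\ell_i^2(1+\ell_{jj})\big\rangle.\]
Every derivative of a bracket $\langle\Pi\rangle$ is again such a bracket, so \eqref{young} justifies differentiation under the integral in $r$. Thus $\partial_j\cV=-\eps\cA_j$ and $q\,\partial_j[\ell_i^2]=\cD_{ij}$. The remaining claims follow from $\cA_i=\cV-q[\ell_i^2]$, from \eqref{euler}, and from $\partial_i\partial_j=\partial_j\partial_i$.
\end{proof}

Fix integers $0\le k_1<s<k_2\le d$. \emph{Blocks} now refer to $\R^d=\R^{k_1}\oplus\R^{k_2-k_1}\oplus\R^{d-k_2}$, and conditions on a block of size zero are void. Put
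\[\cN_k=\sum_{j>k}\cA_j,\qquad\cY=\frac{\cN_{k_1}}{s-k_1}+\frac{\cN_{k_2}}{k_2-s}.\]
Lemma \ref{deriv} gives $\cN_{k_1}\ge(s-k_1)\cV$, so
\begin{equation}\label{YV}
\cV\le\cY\lesssim\cV.
\end{equation}
Block diagonal orthogonal maps preserve $\cV$ and $\cY$, and also $\cM_k$ and $\cQ_k$ for $k=k_1,k_2$.

\begin{lem}\label{flow}
Let $X=X_1\oplus X_2\oplus X_3$ be symmetric, with $X_1\ge\sigma+1$, $\|X_2\|\le\sigma$ and $X_3\le-\sigma-1$. Along the path $t\mapsto e^{tX}\eta$,
\[\frac{d\cY}{dt}\le-\eps(\operatorname{tr}X_1-d\sigma)\cY+C\eps^2\cV+\sum_{k=k_1,k_2}\Big(C\eps\cQ_k-\frac1d\cM_k\Big),\]
where $C$ depends only on $d$, $s$ and an upper bound for $\|X\|$.
\end{lem}

\begin{proof}
After rotating each block, we may assume $X=\operatorname{diag}(\zeta_1,\dots,\zeta_d)$. For $i\le k<j$, Lemma \ref{deriv} and \eqref{euler} give
\begin{align*}
\partial_i\cN_k&=-\eps\cN_k-\sum_{l>k}\cD_{il},\\
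\partial_j\cN_k&=\sum_{l>k}\partial_l\cA_j=\Big(-\eps s-\sum_{l\le k}\partial_l\Big)\cA_j=\eps(k-s)\cA_j+\sum_{l\le k}\cD_{lj}.
\end{align*}
Therefore
\[\frac{d\cN_k}{dt}=-\eps\Big(\sum_{i\le k}\zeta_i\Big)\cN_k+\eps(k-s)\sum_{j>k}\zeta_j\cA_j-\sum_{i\le k<j}(\zeta_i-\zeta_j)\cD_{ij}.\]
Divide by $|k-s|$ and add the cases $k=k_1,k_2$. The terms $\zeta_j\cA_j$ with $j>k_2$ cancel, and we get
\[\frac{d\cY}{dt}=-\eps(\operatorname{tr}X_1)\cY-\eps\Big(\frac{(\operatorname{tr}X_2)\cN_{k_2}}{k_2-s}+\sum_{k_1<j\le k_2}\zeta_j\cA_j\Big)-\sum_{k=k_1,k_2}\ \sum_{i\le k<j}\frac{\zeta_i-\zeta_j}{|k-s|}\cD_{ij}.\]
The middle term is at most $\eps d\sigma\cY$, because $\cA_j\le\cV\le\cN_{k_1}/(s-k_1)$. The coefficients in the last sum lie between $1/d$ and a constant. Finally,
\[-\cD_{ij}\le q\big[-\ell_{ij}^2+\eps^2\ell_i^2\ell_j^2+\eps\ell_i^2(1+\ell_{jj})\big],\]
and $[\ell_i^2\ell_j^2]\lesssim\cV$ by \eqref{compare}.
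\end{proof}

\subsection{A twisting system of branches}
Let $T$ and $p$ be as in Theorem \ref{mtp1}. Choose an ergodic $\mu$ whose entropy $h$ satisfies $h-\chi^s>p$, where $\chi^s=\chi^s(\mu)$. Put
\[\chi=\chi_{\lceil s\rceil},\qquad k_1=\#\{i\colon\chi_i<\chi\},\qquad k_2=\#\{i\colon\chi_i\le\chi\}.\]
Then $k_1<s<k_2$ and $s\chi-\chi^s=\sum_{i\le k_1}(\chi-\chi_i)$. Let $\Delta$ be the least difference of distinct exponents, or $1$ if all exponents are equal. Fix $\delta>0$ with
\[10\delta<\Delta,\qquad p+10d\delta<h-\chi^s.\]

For a small $\kappa>0$, let $\cC$ be the compact set of flags $V_1\subset V_2$ in which $V_j$ is the graph of a linear map $\R^{k_j}\to\R^{d-k_j}$ of norm at most $\kappa$. Call an invertible matrix $B$ \emph{$(N,\sigma)$-regular} if it maps $\cC$ into the interior of $\cC$ and if, for every flag in $\cC$, the maps $B_1,B_2,B_3$ induced by $e^{N\chi}B$ on $V_1$, $V_2/V_1$, $\R^d/V_2$ satisfy
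\begin{equation}\label{reg}
\|B_1^{-1}\|,\ \|B_3\|\le e^{-N(\Delta-\sigma)},\qquad\|B_2^{\pm1}\|\le e^{N\sigma},\qquad|\det B_1|\ge e^{N(s\chi-\chi^s-d\sigma)}.
\end{equation}
For fixed $\sigma$, a product of regular matrices is regular, and the values of $N$ add. We fix $\kappa$ so small that all matrices near the set $\mathscr D$ of (F4) are $(1,2\delta)$-regular.

A \emph{regular system} consists of a small ball $U\subset\R^d$ and a finite set $\cF$ of branches of the same order $N$, such that $g(\overline U)\subset U$ and $D_xg$ is $(N,3\delta)$-regular for all $g\in\cF$ and $x\in\overline U$. The integer translates of $\overline U$ are disjoint, so the sets $g(\overline U)$ are disjoint.

The derivatives of a regular system can be put in block diagonal form, as follows. Let $\Omega=\cF^{\mathbb N}$. Let $\Xi$ be the compact set of $(x,K)\in\overline U\times O(d)$ with $(K\R^{k_1},K\R^{k_2})\in\cC$. Given $\xi=(x_0,K_0)\in\Xi$ and $\omega=(g_1,g_2,\dots)\in\Omega$, define $\xi_m=(x_m,K_m)\in\Xi$ by
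\[x_m=g_m(x_{m-1}),\qquad e^{N\chi}(D_{x_{m-1}}g_m)K_{m-1}=K_mR_m,\]
where $R_m$ is upper triangular with positive diagonal. Let $G_m$ be the block diagonal part of $R_m$. Its blocks obey \eqref{reg} with $\sigma=3\delta$. Put
\[L(\xi,\omega)=\lim_{m\to\infty}(G_m\cdots G_1)^{-1}R_m\cdots R_1.\]
Consecutive terms differ by the left factor $(G_{m-1}\cdots G_1)^{-1}G_m^{-1}R_m(G_{m-1}\cdots G_1)$, which tends to the identity exponentially fast by \eqref{reg}. So $L$ is continuous and block upper triangular, with identity blocks on the diagonal.

With $L_m=L(\xi_m,(g_{m+1},g_{m+2},\dots))$, we have $L_mR_m=G_mL_{m-1}$. Hence
\begin{equation}\label{diag}
e^{mN\chi}D_{x_0}(g_m\circ\dots\circ g_1)=K_mL_m^{-1}G_m\cdots G_1L_0K_0^{-1}.
\end{equation}
For $k=k_1,k_2$, this sequence therefore has the fast plane
\[F_k(x_0,\omega)=K_0L_0^{-1}(\{0\}\times\R^{d-k}),\]
which is complementary to $K_0\R^k$.

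\begin{lem}\label{system}
For a suitable basis of $\R^d$, declared orthonormal, there is a regular system with $N\delta\ge1$ and $\#\cF\ge e^{N(h-2\delta)}$ that has the following property.
\begin{itemize}
\item[(T)] For $k=k_1,k_2$, every $x\in\overline U$ and every $k$-plane $V$, the set of $\omega$ with $F_k(x,\omega)\cap V=\{0\}$ is dense in $\Omega$.
\end{itemize}
\end{lem}

\begin{proof}
\emph{Step 1: many regular branches.} By (F4), there is a set $\Lambda_0$ of positive $\hat\mu$-measure on which $\|\Psi(\hat T^{-j}\hat x)^{\pm1}\|\lesssim\vartheta^{-\alpha j/2}$ for all $j\ge0$, uniformly in $\hat x$. Take a point $(x_*,\Psi_*)$ in the support of the distribution of $(x_0,\Psi(\hat x))$ on $\Lambda_0$. Use the columns of $\Psi_*$ as the basis, so that $\Psi_*=\mathrm{Id}$. For small $\rho$ put
\[U=B(x_*,\rho),\qquad\Lambda=\{\hat x\in\Lambda_0\colon|x_0-x_*|<\rho/2,\ \|\Psi(\hat x)-\mathrm{Id}\|<\rho\},\]
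and identify $U$ with one of its lifts. By ergodicity, $\hat\mu(\Lambda\cap\hat T^{-n}\Lambda)>\hat\mu(\Lambda)^2/2>0$ for arbitrarily large $n$.

Each $\hat x$ in this intersection determines a branch $f$ of order $n$ with $f(x_n)=x_0$. Let $\cF_0$ be the set of these branches. If $n$ is large, they map $\overline U$ into $U$. For $y\in\overline U$, the point $y_j=T^{n-j}f(y)$ lies within $O(\rho\vartheta^j)$ of $x_{n-j}$ on the torus. In
\[D_yf=(D_{y_n}T)^{-1}\cdots(D_{y_1}T)^{-1},\]
insert $\Psi(\hat T^{n-j}\hat x)\Psi(\hat T^{n-j}\hat x)^{-1}$ between the factors with indices $j+1$ and $j$. Since $\hat T^n\hat x\in\Lambda_0$ and $DT$ is $\alpha$-H\"older, this writes $D_yf$ as a product of $n$ matrices, each within $O(\rho^\alpha)$ of $\mathscr D$. So $D_yf$ is $(n,2\delta)$-regular if $\rho$ is small.

The sets $f(U)$ cover the projection of $\Lambda\cap\hat T^{-n}\Lambda$. Each lies in the Bowen ball $B_n(x,O(\rho))$ about any of its points $x$. Thus (F3) gives $\#\cF_0\ge e^{n(h-2\delta)}$ when $n$ is large.

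\emph{Step 2: adding twist.} Property (T) is trivial for $k=0$ and $k=d$, and we ignore these values. Fix $f\in\cF_0$ and apply \eqref{diag} to the system $\cF_0$ with $\omega=(f,f,\dots)$. It shows that $k_1,k_2$ are gaps of $f$. It also shows that $V_j$ is complementary to $F_{k_j}(x)$ for all $x\in\overline U$ and $(V_1,V_2)\in\cC$. By (F1), $D_xf^M(\cC)$ shrinks to the flag $\Sigma=(\Sigma_{k_1},\Sigma_{k_2})$ as $M\to\infty$, uniformly in $x\in\overline U$. This flag lies in $\cC$ and is fixed by $D_{x_f}f$, so it is interior to $\cC$.

By twisting and compactness of the Grassmannian, there is a finite set $Z$ of admissible vectors with the following property: for $x'$ near $x_f$ and $k=k_1,k_2$, every $k$-plane is complementary to $F_k(x'+z)$ for some $z\in Z$. By admissibility and (F1), there is $M_0$ such that, for all $z\in Z$,
\[f^{M_0}(x_f+z)\in U,\qquad D_{x_f+z}f^{M_0}(\Sigma)\in\operatorname{int}\cC.\]
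For large $M$ consider the branches
\[g_z(x)=f^M\big(f^M(x)+z\big),\qquad z\in Z,\]
of order $N=2Mn$. Such a branch applies first $f^M$, then the fixed map $f^{M_0}(\cdot+z)$, and then $f^{M-M_0}$. The first two maps together send $\overline U$ into $U$ and $\cC$ into $\cC$. The middle map affects \eqref{reg} only by bounded factors. Hence $g_z(\overline U)\subset U$, and $D_xg_z$ is $(N,3\delta)$-regular for large $M$.

Let $\cF$ consist of the $g_z$ and of all compositions of $2M$ members of $\cF_0$. This is a regular system of the required size. For $\omega=(g_z,f^{2M},f^{2M},\dots)$, uniqueness of fast planes gives
\[F_k(x,\omega)=(D_xf^M)^{-1}F_k\big(f^M(x)+z\big).\]
Thus for all $x\in\overline U$ and $V$ there is some $\omega$ with $F_k(x,\omega)\cap V=\{0\}$. To prescribe an initial word with composition $g$, apply this to $g(x)$ and $D_xg(V)$. This proves (T).
\end{proof}

\subsection{The linear estimate}\label{s:lin}
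Fix the system of Lemma \ref{system}. Write the polar decomposition of $G_1$ as $G_1=Oe^X$, with $O$ orthogonal and $X$ symmetric, both block diagonal. For $t\in[0,1]$ put
\[H=H(\xi,\omega,t)=e^{tX}L(\xi,\omega).\]
This is a continuous function on a compact set. Let $\E$ denote the average over $\omega$, for the uniform Bernoulli measure, and over $t\in[0,1]$.

\begin{lem}\label{rigid}
For every $\beta>0$ there is $C_\beta$ such that, for all $\eps$, $\xi$, $\eta$ and $k=k_1,k_2$,
\[\E\,\cQ_k(H\eta)\le\beta\,\cV(\eta)+C_\beta\,\E\,\cM_k(H\eta).\]
\end{lem}

\begin{proof}
We may assume $0<k<d$. Let $\mathcal K$ be the set of Radon measures $\nu$ with $\int\varphi_0\,d\nu\le1$. It is compact in the vague topology. With $u$ and $\ell$ formed from $\nu$, put
\[\mathsf q_\nu=u^q\sum_{i\le k<j}\ell_i^2(1+\ell_{jj}),\qquad\mathsf m_\nu=u^q\sum_{i\le k<j}\ell_{ij}^2,\]
and let both be zero if $\nu=0$. Define
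\[\mathsf Q(\eps,\xi,\nu)=\E\,\mathsf q_{H\nu}(0),\qquad\mathsf M(\eps,\xi,\nu)=\E\int_{|y|\le1}\mathsf m_{H\nu}(y)\,dy.\]
These functions are continuous on $[0,1]\times\Xi\times\mathcal K$. Indeed, the derivatives of $\varphi$ decay faster than $\varphi_0$, and at $\nu=0$ we use the first inequality in \eqref{moment}.

\emph{Claim: if $\mathsf M=0$, then $\mathsf Q=0$.} Let $\xi=(x,K)$, $\nu\ne0$ and $\mathsf M=0$. By continuity and real analyticity, the mixed derivatives $\ell_{ij}$, $i\le k<j$, of $H\nu$ vanish identically for every $(\omega,t)$. So the Laplace transform of the measure $e^{-|v|^2/2}d(H\nu)(v)$ factorizes, and $H\nu$ is a product measure on $\R^k\times\R^{d-k}$.

Write $K^{-1}F_k(x,\omega)=\{(\Theta_\omega v'',v'')\colon v''\in\R^{d-k}\}$, and let $J_\omega(v',v'')=(v'-\Theta_\omega v'',v'')$. The matrix $HJ_\omega^{-1}$ preserves both factors. Hence $J_\omega\nu$ is a product for every $\omega$. Fix $\omega_0$ and write $J_{\omega_0}\nu=\nu'\times\nu''$.

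If $\nu''$ is carried by one point, then every $H\nu$ is carried by a translate of $\R^k\times\{0\}$. In that case $1+\ell_{jj}=0$ for $j>k$, and $\mathsf Q=0$.

Otherwise, let $e\neq0$ be a difference of two points of $\operatorname{supp}\nu''$. The fibre measure of $J_\omega\nu$ over $v''$ is the translate of $\nu'$ by $(\Theta_{\omega_0}-\Theta_\omega)v''$. As $J_\omega\nu$ is a product, these translates are proportional to one another for almost all $v''$. By continuity, this holds for all $v''\in\operatorname{supp}\nu''$. So translation by $(\Theta_\omega-\Theta_{\omega_0})e$ multiplies $\nu'$ by a constant. The constant is $1$, because $\nu'$ has polynomial growth. Thus $(\Theta_\omega-\Theta_{\omega_0})e$ lies in the closed group $\Gamma$ of translations that preserve $\nu'$.

Suppose that $\Gamma\ne\R^k$. Then there is a nonzero linear form $\lambda$ with $\lambda(\Gamma)\subset\Z$. By continuity, $\lambda((\Theta_\omega-\Theta_{\omega_0})e)=0$ for all $\omega$ near $\omega_0$. For these $\omega$, the $k$-plane
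\[(\ker\lambda\times\{0\})+\R\,(\Theta_{\omega_0}e,e)\]
contains the nonzero vector $(\Theta_\omega e,e)\in K^{-1}F_k(x,\omega)$. This contradicts (T). Hence $\Gamma=\R^k$, and every $H\nu$ is invariant under $\R^k\times\{0\}$. So $\ell_i=0$ for $i\le k$, and the claim follows.

By the claim, $\mathsf M$ is bounded away from zero on the compact set $\{\mathsf Q\ge\beta\}$. Hence $\mathsf Q\le\beta+C_\beta\mathsf M$ everywhere. For $v\in\R^d$, apply this to the translate of $\eta$ by $-v$, divided by $w(v)$. This gives
\[\E\,\mathsf q_{H\eta}(Hv)\le\beta\,w(v)^q+C_\beta\,\E\int_{|y|\le1}\mathsf m_{H\eta}(Hv+y)\,dy.\]
Integrate in $v$, using \eqref{young} and $|\det H|\asymp1$. Then replace $\eta$ by $(r\,\mathrm{Id})\eta$ and integrate against $r^{\eps s}dr/r$. The lemma follows after rescaling $\beta$.
\end{proof}

\begin{prop}\label{linear}
There are $\eps\in(0,1]$ and $C$ such that, for all $x\in\overline U$, $m\ge1$ and $\eta$,
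\[\E\,\cI\big(D_x(g_m\circ\dots\circ g_1)\,\eta\big)\le Ce^{\eps mN(\chi^s+7d\delta)}\,\cI(\eta).\]
\end{prop}

\begin{proof}
Put $\gamma=N(s\chi-\chi^s-7d\delta)$, and take $\eps$ with $\eps|\gamma|\le1$. By \eqref{reg} and $N\delta\ge1$, Lemma \ref{flow} applies to $X$ with $\sigma=3N\delta$, and $\operatorname{tr}X_1-d\sigma\ge\gamma+1$. Integrate the $t$-derivative of $e^{\eps\gamma t}\cY(H\eta)$ over $[0,1]$. Since $\cY(H\eta)\ge\cV(H\eta)\asymp\cV(\eta)$, we obtain
\[e^{\eps\gamma}\E\,\cY(G_1L_0\eta)-\E\,\cY(L_0\eta)\le(C\eps^2-c\eps)\cV(\eta)+\sum_{k=k_1,k_2}\E\big(C\eps\cQ_k(H\eta)-c\cM_k(H\eta)\big),\]
with $c,C>0$ independent of $\eps$, $\xi$ and $\eta$.

Apply Lemma \ref{rigid} with $\beta=c/(4C)$. Then fix $\eps$ so small that $C\eps\le c/2$ and $CC_\beta\eps\le c$. The right side becomes non-positive. Thus, for all $\xi$ and $\eta$,
\[\E\,\cY(L_1R_1\eta)\le e^{-\eps\gamma}\,\E\,\cY(L_0\eta).\]
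Start from $\xi=(x,\mathrm{Id})$. The state $\xi_j$ and the measure $R_j\cdots R_1\eta$ depend only on $g_1,\dots,g_j$. We may therefore apply the last inequality conditionally on these letters, for $j=0,\dots,m-1$. This gives
\[\E\,\cY(L_mR_m\cdots R_1\eta)\le e^{-\eps\gamma m}\,\E\,\cY(L_0\eta).\]
Now use $\cY\asymp\cI$, which follows from \eqref{compare} and \eqref{YV}, together with the boundedness of $L_m^{\pm1}$ and the identity
\[D_x(g_m\circ\dots\circ g_1)=e^{-mN\chi}K_mR_m\cdots R_1.\]
The scalar $e^{-mN\chi}$ multiplies $\cI$ by $e^{\eps smN\chi}$, and the proposition follows.
\end{proof}

\subsection{Proof of Theorem \ref{mtp1}}
Take $\eps$ from Proposition \ref{linear}. Fix a large $m$ and write $g=g_m\circ\dots\circ g_1$. For a probability measure $\eta$ on $\overline U$ with $\cI(\eta)<\infty$, let $\mathcal P\eta=\E\,g\eta$.

Cover $\overline U$ by grid cubes $Q$ and choose $x_Q\in Q\cap\overline U$. Take the grid so fine that, for each of the finitely many maps $g$,
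\[|g(x)-g(y)|\ge\tfrac12|D_{x_Q}g\,(x-y)|\qquad\text{for }x,y\in3Q\cap\overline U.\]
Distinct words have disjoint images $g(\overline U)$. Hence there is $r_0=r_0(m)>0$ such that, for $x\in Q\cap\overline U$ and $r\le r_0$,
\[\mathcal P\eta\big(B(g(x),r)\big)\le(\#\cF)^{-m}\,\eta\{y\in3Q\colon|D_{x_Q}g\,(x-y)|<2r\}.\]
The radii $r>r_0$ contribute at most a constant $C_m$ to $\cI(\mathcal P\eta)$. Therefore
\[\cI(\mathcal P\eta)\le2^{\eps s}(\#\cF)^{-\eps m}\sum_Q\E\,\cI\big((D_{x_Q}g)(\eta|_{3Q})\big)+C_m.\]
Since $\sum_Q\cI(\eta|_{3Q})\le3^d\cI(\eta)$, Proposition \ref{linear} bounds the first term by
\[Ce^{-\eps mN(h-\chi^s-9d\delta)}\cI(\eta),\]
with $C$ independent of $m$. For large $m$ we thus have $\cI(\mathcal P\eta)\le e^{-\eps mNp}\cI(\eta)+C_m$. Since $p>0$, iteration gives
\begin{equation}\label{iterate}
\cI(\mathcal P^j\eta)\le e^{-\eps jmNp}\,\cI(\eta)+C'\qquad(j\ge0).
\end{equation}

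Now let $\eta$ be a probability measure on $\T^d$, and lift it to $[0,1)^d$. This does not increase $\cI$. For every large $n'$, some branch $f$ of order $n'$ maps $[0,1]^d$ into $U$: take one whose image contains the centre of $U$. Write $n=n'+jmN$ with $n'$ large but bounded, and let $\eta_n$ be the projection of $\mathcal P^j(f\eta)$ to $\T^d$. Then $T^n\eta_n=\eta$. The map $f$, the change of basis and the projection of $\overline U$ are uniformly bi-Lipschitz, so \eqref{iterate} completes the proof. \qed

\subsection{Proof of Theorem \ref{mtp2}}
For the lower bound we may increase $p$, and increase $s$ slightly, so that $p>0$ and $s\notin\Z$. Let $\theta=\cH^t_\infty(E)>0$. A Frostman measure $\eta$ on $E$ satisfies $\cI(\eta)\lesssim\theta^{-\eps}$, because $t>s$. Theorem \ref{mtp1} gives a probability measure $\eta_n$ on $T^{-n}E$ with
\[\cI(\eta_n)^{-1/\eps}\gtrsim\min\{1,e^{np}\theta\}.\]
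On a set of $\eta_n$-measure at least $1/2$ we have
\[\int_0^\infty\big(\eta_n(B(x,r))/r^s\big)^\eps\,\frac{dr}r\le2\cI(\eta_n).\]
Restricting the integral to $[r,2r]$ gives $\eta_n(B(x,r))\lesssim\cI(\eta_n)^{1/\eps}r^s$ for these $x$ and all $r$. The mass distribution principle now gives the lower bound.

For the upper bound, fix a large $m$. There is $r_0>0$ such that every branch $f$ of order $m$ maps each ball $B(y,r)$ with $r\le r_0$ into the ellipsoid $f(y)+D_yf(B(0,2r))$. Let $\alpha_i$ be the singular values of $D_yf$, and let $k=\lceil s\rceil$. The ellipsoid is covered by at most $C_d\prod_{i<k}(\alpha_i/\alpha_k)$ balls of radius $\alpha_kr\le r$. The $s$-th powers of their radii sum to at most $C_d\phi^s(D_yf)r^s$.

By (F2), if $m$ is large, a cover of $E$ by balls of radii $r_i\le r_0$ therefore yields a cover of $T^{-m}E$ by balls of radii $r_i'\le r_0$ with $\sum (r_i')^s\le e^{mp'}\sum r_i^s$. Iterate this. The restriction to radii at most $r_0$ and the remaining iterates, fewer than $m$, cost only a constant factor. \qed

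\section{Proof of Theorem \ref{main}}\label{s:main}

\subsection{The lower bound in Theorem \ref{main}}
Let $0<s<t<s_*$. The series diverges at $t$, so $e^{nP(t)}\cH^t_\infty(E_n)\ge n^{-2}$ for infinitely many $n$. We consider only large $n$ of this kind. Put $j=\lfloor\sqrt n\rfloor$. Theorem \ref{mtp2}, with $P(t)<p<P(s)$, gives
\[\cH^s_\infty(T^{-(n-j)}E_n)\gtrsim1.\]
So $T^{-(n-j)}E_n$ carries a probability measure $\nu_n$ with $\nu_n(B(x,r))\lesssim r^s$, uniformly in $n$.

We use the remaining $j$ iterates to spread $\nu_n$ over the torus. Extend $\nu_n$ periodically to $\R^d$ and define
\[\mu_n(B)=\int_{T^jB}J\,d\nu_n,\qquad J=|\det DT^{-j}|.\]
This measure is $\Z^d$-periodic, and on the torus it is carried by $T^{-n}E_n$. Since $T$ is $C^{1+\alpha}$ and expanding, $J(y)\asymp J(y')$ for $|y-y'|\le\sqrt d$, uniformly in $j$.

Let $0<r\le1$, and cover $T^jB(x,r)$ by the grid cubes $Q$ of side $r$ that meet it. These cubes lie in $T^jB(x,Cr)$, and each satisfies $\nu_n(Q)\lesssim r^{s-d}\mathcal L^d(Q)$. Hence
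\[\mu_n(B(x,r))\lesssim r^{s-d}\int_{T^jB(x,Cr)}J\,d\mathcal L^d\lesssim r^s.\]
Next use half-open unit cubes. Each has $\nu_n$-measure $1$, and its image under $T^{-j}$ has diameter at most $C\vartheta^j$. Thus
\[\mathcal L^d\big(B(x,r-C\vartheta^j)\big)\lesssim\mu_n(B(x,r))\lesssim\mathcal L^d\big(B(x,r+C\vartheta^j)\big).\]
In particular $\mu_n(\T^d)\asymp1$. The normalized measures satisfy the hypotheses of Lemma \ref{lip}, so $W(T,\mathcal E)\in\mathcal G^s(\T^d)$. Now let $s\to s_*$.

\subsection{The upper bound in Theorem \ref{main}}
Suppose that the series converges at $t$, and let $t<s<d$. Theorem \ref{mtp2}, with $p'=P(t)$, gives
\[\cH^s_\infty(T^{-n}E_n)\lesssim e^{nP(t)}\cH^s_\infty(E_n)\lesssim e^{nP(t)}\cH^t_\infty(E_n).\]
The right side is summable, so $\cH^s_\infty(W(T,\mathcal E))=0$. Hence $\dimh W(T,\mathcal E)\le s_*$. \qed

\section{Proofs of Theorem \ref{which}, the corollaries and Example \ref{ex}}\label{s:rest}

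\subsection{Proof of Theorem \ref{which}}
(1) Nearby maps have nearby lifts, so locally the branches $f=T^{-n}(\cdot+z_0)$ are indexed by the countably many pairs $(n,z_0)$. It suffices to show that the twisting condition for one pair holds on an open dense set. The set of gaps of $f$ is locally constant on an open dense set, and we work there. By compactness of the Grassmannians, the condition involves only finitely many $z$. It is therefore open by (F1).

For density, choose on the torus a non-periodic preimage $b$ of $x_f$. For large $l$, choose distinct points $b_1,\dots,b_R\in T^{-l}(b)$, where $R=d^2$. Choose $z_i\in\Z^d$ so that the backward orbit of $x_f+z_i$ defined by the iterates of $f$ passes through $b_i$ at step $l+1$.

On each of these orbits, the point at step $m$ needs exactly $m$ iterates to reach the periodic orbit. So $b_i$ occurs once on the $i$-th orbit and on none of the others. The orbits accumulate only on the periodic orbit. Hence a $C^r$-small perturbation supported near the $b_i$ can keep all these orbits while changing the matrices $D_{b_i}T$ freely in a neighbourhood.

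Such perturbations fix the planes $\Sigma_k$ and move the $R$ flags $(F_k(x_f+z_i))_k$ independently through open sets. Meeting a given $k$-plane nontrivially is an algebraic condition of codimension one on each flag, and the $k$-planes form a variety of dimension $k(d-k)<R$. For a generic perturbation, therefore, all $z_i$ are admissible and no $k$-plane meets all the $F_k(x_f+z_i)$ nontrivially.

\smallskip
(2) Suppose that twisting fails for a branch $f$ of order $n$. Then $1$ is a gap of $f$. For $x\in\T^2$ put
\[\Phi(x)=\{F_1(x+z)\colon z\in\Z^2\}.\]
Since $z=0$ is admissible, the failure means that $\Phi(x_f)\subset\{F_1(x_f),\Sigma_1\}$. The field $F_1$ is $f$-invariant, so $D_xT^n\,\Phi(x)\subset\Phi(T^nx)$. Hence each set $\{x\colon\#\Phi(x)\ge j\}$ is open and forward invariant under $T^n$. As $T$ is expanding, such a set is empty or equal to $\T^2$.

Thus $\#\Phi$ is constant and equals $1$ or $2$. So $\Phi$ is a continuous $T^n$-invariant field, and it contains the eigenline $F_1(x_f)$. \qed

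\subsection{Proofs of Corollaries \ref{balls} and \ref{limit}}
We have $\cH^s_\infty(B(y,r))\asymp r^s$ for $r\le1$. The series $\sum e^{nP(s)}\psi(n)^s$ converges if $P(s)<s\tau$ and diverges if $P(s)>s\tau$. This proves Corollary \ref{balls}.

In Corollary \ref{limit}, $T_j$ has topological entropy $\sum_il_i$ for large $j$. Invariant cones at the spectral gaps of $A$ show that the exponents of all ergodic measures of $T_j$ tend uniformly to $l_1,\dots,l_d$. So the pressure of $T_j$ tends uniformly to that of $A$, which is
\[\min_{1\le i\le d}\Big((i-s)l_i+\sum_{m>i}l_m\Big).\]
The roots of $P(s)=s\tau$ therefore tend to $\hat s$. \qed

\subsection{Proof of Example \ref{ex}}
The case $a=0$ is the formula for diagonal matrices in \cite{LLVZ} and \cite[Theorem 1.1]{HHLW}.

Let $a\ne0$. The derivative of $T_a$ is triangular with diagonal $(2,16)$. So $T_a$ is expanding, and every ergodic measure has exponents $\log2$ and $\log16$. For every branch, $\Sigma_1$ is horizontal and $F_1(x)$ is spanned by
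\[\Big(\frac{\pi a}8\sum_{j\ge1}8^{1-j}\cos2\pi t_j,\ 1\Big),\]
where $t_1,t_2,\dots$ are the second coordinates of the backward orbit of $x$. In particular, every $z$ is admissible.

As $x$ runs through $x_f+\Z^2$, the number $t_1$ takes $16$ equally spaced values modulo one. So $\cos2\pi t_1$ takes a value above $0.9$ and a value below $-0.9$. The remaining terms sum to at most $1/7$ in absolute value. Hence two different lines occur, and $T_a$ is twisting.

The topological entropy is $\log32$, so $P(s)=(8-4s)\log2$ on $[1,2]$. The equation $P(s)=s\log2$ gives $s=8/5$. \qed

\end{document}
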